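\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\bbz{\mathbb{Z}}
\def\bbq{\mathbb{Q}}
\def\bbr{\mathbb{R}}
\def\bbc{\mathbb{C}}
\def\bba{\mathbb{A}}
\def\bbp{\mathbb{P}}
\def\bbg{\mathbb{G}}
\def\bbn{\mathbb{N}}
\def\bbv{\mathbb{V}}
\def\bbw{\mathbb{W}}
\def\gfr{\mathfrak{g}}
\def\nfr{\mathfrak{n}}
\def\sfr{\mathfrak{s}}
\def\ocal{\mathcal{O}}
\def\dcal{\mathcal{D}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\fix{fix}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\vol{vol}

\begin{document}
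\title[Level varieties of semisimple local systems]{Level varieties of semisimple local systems:\\ general type and uniform open image}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14D07, 14E20, 11G10, 22E35}

\begin{abstract}
Let $X$ be a smooth quasi-projective complex variety with an $\ell$-adic local system whose monodromy group $\Pi$ has semisimple Lie algebra. We prove that the cover of $X$ attached to any open subgroup of $\Pi$ of large index dominates a positive-dimensional variety of general type. The subgroup need not be normal, and $X$ may have any dimension. A similar statement holds for congruence subgroups of arbitrary level. For an integral variation of Hodge structure we also prove that the curves of bounded gonality in $X$ have only finitely many $\ell$-adic monodromy groups up to conjugacy. This is a uniform open image theorem over complex function fields, for a base of any dimension. Over number fields we deduce that the Bombieri--Lang conjecture implies the uniform open image theorem in all dimensions, and the uniform boundedness of $\ell$-primary torsion on abelian varieties.
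\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The main results.}
Let $X$ be a smooth quasi-projective complex variety and let $\rho:\pi_1(X)\to\Gamma$ be a surjective homomorphism. A finite-index subgroup $H$ of $\Gamma$ determines a connected finite \'etale cover $X_H\to X$, called a {\em level variety}. If $\Gamma$ is dense in a profinite group $\Pi$ and $U\subseteq\Pi$ is an open subgroup, we write $X_U$ for $X_{\Gamma\cap U}$. The modular curves $Y_0(N)$, $Y_1(N)$ and $Y(N)$ are the basic examples.

In an arithmetic family over $X$, a point whose Galois image lies in $U$ lifts to $X_U$. So a uniform bound for Galois images should come from the principle that $X_U$ has few points once $U$ has large index. When $X$ is a curve, the geometric half of this principle says that the genus and the gonality of $X_U$ grow. Our aim is to prove the geometric half in every dimension.

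\begin{thm}\label{t:ladic}
Let $\rho:\pi_1(X)\to\GL_m(\bbz_\ell)$ be a representation and let $\Pi$ be the closure of its image. Suppose that the Lie algebra of $\Pi$ is semisimple. Then there is a number $B$ such that, for every open subgroup $U$ of $\Pi$ of index greater than $B$, the variety $X_U$ dominates a positive-dimensional variety of general type.
\end{thm}

For a representation with rational entries the level can be arbitrary. A {\em congruence subgroup} of $\Gamma\subseteq\GL_m(\bbz[1/q_0])$ is a subgroup containing the kernel of reduction modulo some integer coprime to $q_0$. We call $\rho$ {\em big} if every positive-dimensional subvariety through a very general point of $X$ has infinite monodromy on its smooth locus.

\begin{thm}\label{t:adelic}
Let $\rho:\pi_1(X)\to\GL_m(\bbz[1/q_0])$ be a representation with image $\Gamma$. Suppose that the Lie algebra of the Zariski-closure of $\Gamma$ is simple over $\bbq$. Then, for all but finitely many congruence subgroups $H$ of $\Gamma$, the variety $X_H$ dominates a positive-dimensional variety of general type. If $\rho$ is big, then all but finitely many of the $X_H$ are themselves of general type.
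\end{thm}

Over function fields we can prove the Diophantine half as well. A {\em curve} is smooth and connected but need not be complete.

\begin{thm}\label{t:gonality}
Let $\bbv$ be a polarizable variation of $\bbz$-Hodge structure of rank $m$ on $X$, let $\ell$ be a prime, and let $\Pi\subseteq\GL_m(\bbz_\ell)$ be the closure of the monodromy group. Fix $d\ge1$. As $C\to X$ runs through all morphisms from curves of gonality at most $d$, the closures of the images of $\pi_1(C)$ in $\Pi$ form finitely many conjugacy classes.
\end{thm}

Nothing is assumed in Theorem~\ref{t:gonality} about the genus of $C$, its number of punctures, or the degree of its image.

\subsection{Comparison with earlier results.}
When $X$ is a curve, Cadoret and Tamagawa~\cite{CT1,CT2} proved the growth of the genus and of the gonality in $\ell$-adic towers, and deduced their uniform open image theorem. Ellenberg, Hall and Kowalski~\cite{EHK} derived gonality growth from expansion, and Salehi Golsefidy~\cite[\S1.3.3]{SG} applied this to $\ell$-adic towers. The extension to higher dimension was left open. Cadoret~\cite{Cad} formulates it as a conjecture, and proposes to reach it from the Bombieri--Lang conjecture through a conjecture on the geometry of level varieties. Theorem~\ref{t:ladic} provides the geometric statement needed for this; the deduction is Corollary~\ref{c:BL}.

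In higher dimension the general results known to us concern {\em full} level, where the cover is highly ramified along the whole boundary. See Mumford~\cite{Mum}, Nadel~\cite{Nad} and Hwang--To~\cite{HT} for locally symmetric varieties, and Brunebarbe~\cite{Bru1} for variations of Hodge structure. Abramovich and V\'arilly-Alvarado~\cite{AV} showed that Lang's conjecture bounds full level-$\ell^r$ structures on abelian varieties. A cover such as $Y_1(N)$ always has unramified cusps, and covers of this kind were treated in special cases. Borisov~\cite{Bor} proved that only finitely many finite-index subgroups of $\Sp_4(\bbz)$ have a quotient which is not of general type. Bakker and Tsimerman treated pairs of elliptic curves~\cite{BT1} and torsion covers of Hilbert modular varieties~\cite{BT2}; see~\cite{Mem} for rational points on the latter. Looper and Yap~\cite{LY} bound the torsion of abelian varieties over function fields. Their bound covers all primes at once, whereas Theorem~\ref{t:gonality} fixes $\ell$ but controls the whole image and applies to any variation.

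The group-theoretic idea of our proof comes from~\cite[\S5.2 and Appendix A]{SG}: boundedly many copies of the image of a $p$-adic analytic map fill an open set whose size is controlled uniformly in $p$. In~\cite{SG} the map is an orbit map and the copies are added. We apply the idea to a conjugacy class and multiply the copies. It follows that a given loop fixes only a small proportion of the sheets of a deep level variety. Such fixed-point estimates are known in closely related settings~\cite{CT1,ABB,FL}. The passage from subgroups of large index to towers, by means of Frattini subgroups, also follows~\cite{CT1} and~\cite[\S1.3.3]{SG}.

The main step (Theorem~\ref{t:criterion} and Proposition~\ref{p:rational}) is that finitely many fixed-point estimates already force hyperbolic behavior. The weakly ramified part of the boundary has small degree, so one can require sections to vanish along it at a small cost. Counting conditions along the boundary is classical for modular varieties~\cite{Tai,Bor}. The deep input for Theorems~\ref{t:ladic} and~\ref{t:adelic} is a theorem of Cadorel, Deng and Yamanoi~\cite{CDY}, stated below as Theorem~\ref{t:CDY}.

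Theorems~\ref{t:ladic}--\ref{t:gonality} are unconditional, but their constants are not effective. The results over number fields in \S\ref{sss:NF} are conditional.

\subsection{Applications}
\subsubsection{Arithmetic quotients.} Borisov's theorem holds for all Hermitian symmetric domains.

\begin{cor}\label{c:shimura}
Let $\bbg\subseteq\GL_m$ be a connected $\bbq$-group with $\bbq$-simple Lie algebra, whose symmetric space $\dcal$ is Hermitian of positive dimension. Let $\Gamma\subseteq\bbg(\bbz)\cap\bbg(\bbr)^{\circ}$ be an arithmetic subgroup. Then $H\backslash\dcal$ is of general type for all but finitely many congruence subgroups $H$ of $\Gamma$.
\end{cor}
\begin{proof}
The group $\Gamma$ is finitely generated and Zariski-dense, and it acts on $\dcal$ through its quotient by its finite center $Z$. Let $X$ be the Zariski-open subset of the quasi-projective variety $\Gamma\backslash\dcal$ over which $\Gamma/Z$ acts freely. We get a surjection $\pi_1(X)\to\Gamma/Z$. It is big, since a holomorphic map from a smooth quasi-projective variety to a bounded domain is constant. The variety $H\backslash\dcal$ is birational to $X_{HZ/Z}$. Now apply Theorem~\ref{t:criterion} to $\Gamma/Z$, and Proposition~\ref{p:fixadelic} to the congruence subgroups $HZ$.
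\end{proof}

\subsubsection{Abelian varieties over function fields.} The next result contains the $\ell$-primary parts of the geometric analogues of Serre's uniformity problem and of the Frey--Mazur conjecture, in any dimension.

\begin{cor}\label{c:AV}
Fix $g$, $d$ and $\ell$. Let $K$ run through the function fields of complex curves of gonality at most $d$, and let $A,A'$ run through the principally polarized abelian varieties of dimension $g$ over $K$.
\begin{enumerate}
\item The Galois images in $\Aut(T_\ell A)\simeq\GL_{2g}(\bbz_\ell)$ form finitely many conjugacy classes. In particular, those which are open in $\Sp_{2g}(\bbz_\ell)$ have bounded index.
\item There is $r=r(g,d,\ell)$ such that an isomorphism $A[\ell^r]\simeq A'[\ell^r]$ of Galois modules implies $T_\ell A\simeq T_\ell A'$.
\end{enumerate}
\end{cor}
\begin{proof}
There is a quasi-projective scheme carrying an abelian scheme such that every $A$ is the fiber at a $K$-point; take Mumford's scheme of linearly rigidified abelian varieties~\cite[Chapter 7]{MFK}. Stratify it by smooth varieties. Theorem~\ref{t:gonality} for the strata gives (1). For products of two strata it shows that the joint images in $\GL_{2g}(\bbz_\ell)^2$ form finitely many conjugacy classes. For each class, if the two projections are isomorphic modulo every power of $\ell$, then they are isomorphic by compactness. This gives (2).
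\end{proof}

\subsubsection{Galois representations over number fields.}\label{sss:NF}
By the {\em Bombieri--Lang conjecture} we mean that the rational points of a positive-dimensional variety of general type over a number field are never Zariski-dense.

Let $X$ be a smooth, geometrically connected, quasi-projective variety over a number field $K$. Let $\rho:\pi_1^{\rm et}(X)\to\GL_m(\bbz_\ell)$ be continuous. Write $\Pi$ for its image, $\Pi^{\rm geo}$ for the image of the geometric fundamental group, and $\Pi_x$ for the image of the Galois group of a closed point $x$. The group $\Pi_x$ is defined up to conjugacy.

\begin{cor}\label{c:BL}
Assume the Bombieri--Lang conjecture, and suppose that $\Lie\Pi^{\rm geo}$ is semisimple. Then for every $d$ there are a number $B$ and a proper closed subset $Z\subset X$ such that $[\Pi:\Pi_x]\le B$ for all closed points $x\notin Z$ with $[K(x):K]\le d$.
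\end{cor}
\begin{proof}
Suppose not. Since $X$ has countably many closed subsets, there is a sequence $x_i$ of points of degree at most $d$ with $[\Pi:\Pi_{x_i}]\to\infty$ which is {\em generic}: each proper closed subset contains only finitely many terms.

First let $d=1$. By Lemma~\ref{l:limit} we may assume that the $\Pi_{x_i}$ converge to a closed subgroup $H$ which is not open. Put $U=H\Pi_j$, in the notation of that lemma. For large $i$ we have $\Pi_{x_i}\subseteq U$, so $x_i$ lifts to a $K$-point of the cover $X_U$. Hence $X_U$ is geometrically connected and has a dense set of $K$-points. Its degree tends to infinity with $j$. By Theorem~\ref{t:ladic}, for large $j$ it dominates a positive-dimensional complex variety of general type. Spread out this variety and the map, and specialize to a general $\ol{\bbq}$-point of the base. Plurigenera do not drop under specialization, so we may assume that both are defined over a number field. This contradicts the conjecture.

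In general we may assume that all the $x_i$ have degree exactly $d$. They define $K$-points $w_i$ of the variety of unordered $d$-tuples of distinct points of $X$. After passing to a subsequence, the $w_i$ form a generic sequence in a smooth geometrically connected locally closed subvariety $W$. Let $q:W'\to W$ be the tautological cover of degree $d$, and let $e:W'\to X$ be the natural map. The fiber of $q$ over $w_i$ is one closed point, so $W'$ is connected. The map $e$ is dominant, so $e^*\rho$ has open image in $\Pi$. The geometric monodromy Lie algebra of $q_*e^*\rho$ is a subdirect product of copies of $\Lie\Pi^{\rm geo}$, hence semisimple. By the case $d=1$, the Galois images of the $w_i$ have bounded index in the image of $q_*e^*\rho$. Passing to the stabilizer of a summand, we find that $[\Pi:\Pi_{x_i}]$ is bounded, a contradiction.
\end{proof}

\begin{cor}\label{c:torsion}
Assume the Bombieri--Lang conjecture. Then the order of $A(K)[\ell^\infty]$ is bounded in terms of $g$, $d$ and $\ell$, for all abelian varieties $A$ of dimension $g$ over number fields $K$ of degree at most $d$.
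\end{cor}
\begin{proof}
We replace $A$ by $(A\times A^\vee)^4$, which is principally polarized, and adjoin its $3$-torsion. This reduces us to the fibers of one abelian scheme over a quasi-projective base, at points of bounded degree. By Noetherian induction it is enough to bound the torsion over a dense open subset of a smooth geometrically connected base $X$. The geometric monodromy is semisimple~\cite[4.2.9]{Del}, so Corollary~\ref{c:BL} applies. The group $\Pi$ is topologically finitely generated, so all its closed subgroups of index at most $B$ contain one open normal subgroup $U$. The torsion in question is then fixed by $U$. The $U$-invariants of $(\bbq_\ell/\bbz_\ell)^m$ are finite, by the Mordell--Weil theorem for a single fiber over a number field whose Galois image lies in $U$.
\end{proof}

\section{Preliminaries and notation.}
\subsection{Notation.}\label{ss:notation}
From now on varieties are irreducible and complex. A variety is of general type if a smooth projective model of it is. We put $n=\dim X$. Replacing $X$ by a dense open subset changes neither $\Gamma$, nor the birational type of $X_H$, nor the bigness of $\rho$. Bigness also passes to finite \'etale covers. For $\gamma\in\Gamma$ we put
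\[
\fix(\gamma,H):=\frac{|\{gH\in\Gamma/H\mid \gamma gH=gH\}|}{[\Gamma:H]}.
\]

A {\em log model} of $X$ is a smooth projective variety $\ol X$ with a simple normal crossing divisor $D=\sum D_i$, such that $\ol X\setminus D$ is identified with a dense open subset of $X$. We write $\gamma_i\in\Gamma$ for the image of a small loop around $D_i$.

Let $v$ be a divisorial valuation of $\bbc(X)$, given by a prime divisor $E$ on a smooth model. Let $m(v)\in\{1,2,\dots,\infty\}$ be the order of the image in $\Gamma$ of a small loop around $E$. For a non-zero rational $k$-canonical form $\omega$ put
\[
a_v(\omega):=1+\ord_E(\omega)/k.
\]
We use three standard facts.
\begin{enumerate}
\item[(V1)] The form $\omega$ is regular on a smooth projective model if and only if $a_v(\omega)\ge1$ for all $v$.
\item[(V2)] If $w$ lies over $v$ in a finite extension, with ramification index $e$, then $a_w(\omega)=e\,a_v(\omega)$.
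\item[(V3)] If $\eta$ generates $K_{\ol X}+D$ near the generic point of the center of $v$, then $a_v(f\eta^k)=a_v(\eta)+v(f)/k$. Moreover $a_v(\eta)\ge0$, and $a_v(\eta)\ge1$ if the center is not contained in $D$.
\end{enumerate}

\subsection{Semisimplicity is needed.}
For curves it is enough that $\Lie\Pi$ be perfect~\cite{CT1,CT2}. This fails for surfaces. Let $X$ be the total space of the universal elliptic curve over $Y(3)$. It is a rational surface, and $\pi_1(X)=\bbz^2\rtimes\Gamma(3)\subseteq\GL_3(\bbz)$ has perfect Zariski-closure. The subgroup $\ell^j\bbz^2\rtimes\Gamma(3)$ is the trace of an open subgroup of $\Pi$ of index $\ell^{2j}$. Its level variety is multiplication by $\ell^j$, a map from $X$ to itself. So all these level varieties are rational. Their Schreier graphs are Margulis's expanders, so expansion alone does not imply Theorem~\ref{t:ladic}.

\subsection{Limits of subgroups.}
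Let $\Pi$ be a compact $\ell$-adic analytic group. Choose an open normal uniform subgroup $\Pi_0$ and put $\Pi_j=\Pi_0^{\ell^j}$. These groups form a basis of neighborhoods of $1$, and $\Pi_{j+1}$ is the Frattini subgroup of $\Pi_j$~\cite[Chapters 3, 4 and 8]{DDMS}. We say that closed subgroups $H_i$ {\em converge} to a closed subgroup $H$ if, for every $j$, we have $H_i\Pi_j=H\Pi_j$ for all large $i$. This is convergence in the Hausdorff topology, so it does not depend on $\Pi_0$.

\begin{lem}\label{l:limit}
Every sequence of closed subgroups of $\Pi$ has a convergent subsequence. If $H_i$ converges to an open subgroup $H$, then $H_i=H$ for all large $i$.
\end{lem}
\begin{proof}
The first claim follows by a diagonal argument, since each $\Pi/\Pi_j$ is finite. Suppose that $H\supseteq\Pi_j$. For large $i$ we have $H_i\Pi_{j+1}=H$, and hence $(H_i\cap\Pi_j)\Pi_{j+1}=\Pi_j$. The Frattini property gives $H_i\supseteq\Pi_j$, so $H_i=H$.
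\end{proof}

\subsection{Reduction to big representations.}
\begin{lem}\label{l:descent}
Suppose that $\Gamma$ is infinite and has no non-trivial finite normal subgroup. Then there are a dense open subset $X^\circ\subseteq X$, a smooth quasi-projective variety $S$ of positive dimension, a smooth surjection $f:X^\circ\to S$ with connected fibers, and a big surjection $\tau:\pi_1(S)\to\Gamma$, such that $\rho=\tau\circ f_*$ on $\pi_1(X^\circ)$. In particular $X_H$ dominates $S_H$ for every $H$.
\end{lem}
\begin{proof}
By Koll\'ar~\cite[Theorem 4.1]{Kol} there is a dominant rational map $f:X\dashrightarrow S$ with connected general fibers, such that a subvariety through a very general point is contracted by $f$ if and only if it has finite monodromy. After shrinking $X$ and $S$, the map $f$ is smooth and is a topological fiber bundle. The monodromy group of a fiber is a finite normal subgroup of $\Gamma$, hence trivial. So $\rho$ factors through $\pi_1(S)$, and $\dim S>0$. A smooth locally closed subvariety of $S$ has the same monodromy as its preimage. If it has positive dimension and contains a very general point, then the preimage is not contracted, and this monodromy is infinite.
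\end{proof}

For big representations we use the following result.

\begin{thm}[Cadorel--Deng--Yamanoi~\cite{CDY}]\label{t:CDY}
Let $X$ be a smooth quasi-projective variety and $\bbg$ a connected semisimple complex algebraic group. If there is a big representation $\pi_1(X)\to\bbg(\bbc)$ with Zariski-dense image, then $X$ is of log general type.
\end{thm}

\subsection{Covers along the boundary.}\label{ss:covers}
Let $(\ol X,D)$ be a log model and let $\pi:\ol Y\to\ol X$ be the normalization of $\ol X$ in the function field of $X_H$. Over a small polydisc on which $D=\{z_1\cdots z_r=0\}$, each connected component of $\ol Y$ is a quotient of a Kummer cover $z_i=w_i^e$, $1\le i\le r$. This has the following consequences.
\begin{enumerate}
\item[(C1)] The set $\pi^{-1}(D_i)$ is locally irreducible, so its irreducible components are pairwise disjoint.
\item[(C2)] Over a point of $D_i$ which lies on no other component of $D$, the variety $\ol Y$ is smooth. Locally $\pi^*D_i=eB$, where $B$ is a component of $\pi^{-1}(D_i)$ and $e$ is its ramification index.
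\item[(C3)] Let $I$ be a set of positive integers. Let $Z_i$ be the part of the divisor $\pi^*D_i$ supported on the components with ramification index in $I$. By (C1) it is a Cartier divisor, and it agrees with $\pi^*D_i$ near its support. Its degree over $D_i$, counted with multiplicity, is the number of points of $\Gamma/H$ whose $\gamma_i$-orbit has length in $I$.
\end{enumerate}

The next lemma will let us ignore the points where $D$ is singular.

\begin{lem}\label{l:blowup}
Let $(\ol X,D)$ be a log model and let $\Delta=\sum b_iD_i$ with all $b_i>0$. There is a composition $\mu:\ol X'\to\ol X$ of blow-ups of boundary strata of codimension two such that, writing $\mu^*\Delta=\sum b_i'D_i'$, we have $b_i'+b_j'\ge1$ whenever $D_i'$ and $D_j'$ are distinct and meet. Moreover $K_{\ol X'}+D'=\mu^*(K_{\ol X}+D)$, where $D'=\sum D_i'$.
\end{lem}
\begin{proof}
Give each component of $D_i\cap D_j$ the weight $b_i+b_j$. If the least weight is below $1$, blow up a stratum of least weight. The exceptional divisor has that weight as its coefficient. So the stratum disappears, and every new stratum of codimension two has larger weight. All weights are sums of the original $b_i$, and only finitely many such sums are below $1$. Hence the process stops. The last claim holds for each blow-up.
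\end{proof}

\section{Fixed points, ramification, and pluricanonical forms.}
This section reduces Theorems~\ref{t:ladic} and~\ref{t:adelic} to group theory, by way of the following criterion.

\begin{thm}[Few fixed points imply general type]\label{t:criterion}
Let $\gfr\ne0$ be a semisimple Lie algebra over $\bbq$ or $\bbq_\ell$. Let $\Gamma\subseteq\Aut(\gfr)$ be a subgroup whose Zariski-closure contains $\Aut(\gfr)^\circ$, and let $\rho:\pi_1(X)\to\Gamma$ be surjective. Then there are a finite set $F\subseteq\Gamma\setminus\{1\}$ and $\alpha>0$ with the following property. If $H$ has finite index in $\Gamma$ and $\fix(\gamma,H)\le\alpha$ for all $\gamma\in F$, then $X_H$ dominates a positive-dimensional variety of general type. If $\rho$ is big, then $X_H$ is of general type.
\end{thm}

A finite normal subgroup of such a group $\Gamma$ is centralized by a subgroup of finite index, hence by $\Aut(\gfr)^\circ$, and so it is trivial. By Lemma~\ref{l:descent} it is therefore enough to prove the theorem for big $\rho$.

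\subsection{Vanishing along a few sheets.}
\begin{prop}\label{p:vanishing}
Let $(\ol X,D)$ be a log model, $P$ a big divisor on $\ol X$, and $c$ a positive integer. There is $\beta>0$ with the following property. Let $\pi:\ol Y\to\ol X$ be as in \S\ref{ss:covers}, of degree $N$. For each $i$ let $Z_i$ be a divisor as in {\rm (C3)}, of degree at most $\beta N$ over $D_i$. Then $\pi^*P-c\sum_iZ_i$ is big.
\end{prop}
\begin{proof}
Choose an ample divisor $A$ on $\ol X$ such that $A$, $A-P$ and all the $A+D_i$ are base point free. We fix the cover and let $k\to\infty$. For $0\le j<ck$, property (C3) gives an exact sequence
\[
0\to H^0(k\pi^*P-(j+1)Z_i)\to H^0(k\pi^*P-jZ_i)\to H^0(Z_i,\pi^*(kP-jD_i)).
\]
The divisor
\[
(c+1)kA-(kP-jD_i)=k(A-P)+j(A+D_i)+(ck-j)A
\]
is base point free. A general section of it does not vanish at the associated points of $Z_i$. So the last space in the sequence has dimension at most
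\[
h^0(Z_i,(c+1)k\pi^*A)\le\beta N\,(A^{n-1}\cdot D_i)\,\frac{((c+1)k)^{n-1}}{(n-1)!}+o(k^{n-1}).
\]
Now sum over $j$ and $i$. The sections of $k\pi^*P$ which vanish along $ckZ_i$ for every $i$ form a subspace of codimension at most $C\beta Nk^n+o(k^n)$, where $C$ depends only on $A$, $D$ and $c$. They vanish along $ck\sum Z_i$, because $\ol Y$ is normal and the $Z_i$ have no common components. On the other hand $\vol(\pi^*P)=N\vol(P)$, and $\vol(P)>0$. Any $\beta$ with $C\beta<\vol(P)/n!$ has the required property.
\end{proof}

\subsection{Forms on the base.}
We first choose a compactification in which local monodromies cannot cancel. Such compactifications also appear in work on Shafarevich morphisms~\cite{Bru2}.

\begin{lem}\label{l:nocancel}
Suppose that $\Gamma$ is torsion-free. Then $X$ has a log model with the following property. At any point of $D$, let $\gamma_1,\dots,\gamma_r$ be the commuting local monodromies around the components through that point. If $\prod\gamma_i^{u_i}=1$ with all $u_i\ge0$, then $\gamma_i=1$ whenever $u_i>0$.
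\end{lem}
\begin{proof}
Start with any log model. Consider a connected stratum of $D$, lying on exactly the components $D_i$ with $i\in I$. Let $L$ be the kernel of the local monodromy map $\bbz^I\to\Gamma$. It does not depend on the point of the stratum. Since $\Gamma$ is torsion-free, $L$ is the common kernel of finitely many integral linear forms $\lambda=(\lambda_i)_{i\in I}$. To each of them attach the divisors $A_\lambda^{\pm}=\sum_{i\in I}\max(\pm\lambda_i,0)D_i$. Let $\mu$ be a log resolution of the finitely many ideals $\ocal(-A_\lambda^+)+\ocal(-A_\lambda^-)$, which is an isomorphism outside $D$.

Let $E_1,\dots,E_s$ be the new boundary components through a point lying over the given stratum. Put $u^{(j)}=(\ord_{E_j}\mu^*D_i)_{i\in I}$. The monodromy around $E_j$ is the image of $u^{(j)}$. Near the point, one of $\mu^*A_\lambda^+$ and $\mu^*A_\lambda^-$ dominates the other. So for each $\lambda$ the numbers $\lambda(u^{(j)})$ are all non-negative or all non-positive. Therefore, if $\sum w_ju^{(j)}\in L$ with all $w_j\ge0$, then $u^{(j)}\in L$ whenever $w_j>0$.
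\end{proof}

\begin{prop}\label{p:forms}
In the setting of Theorem~\ref{t:criterion}, suppose that $\rho$ is big. Then for some $k\ge1$ there are rational $k$-canonical forms $\omega_0,\dots,\omega_n$ on $X$ such that the functions $\omega_1/\omega_0,\dots,\omega_n/\omega_0$ are algebraically independent, and
\begin{equation}\label{e:good}
a_v(\omega_j)>0\quad\text{and}\quad m(v)\,a_v(\omega_j)\ge1
\end{equation}
for all $j$ and all divisorial valuations $v$.
\end{prop}
\begin{proof}
Embed the field of definition of $\gfr$ in $\bbc$. Suppose first that $\Gamma$ is torsion-free and contained in $\Aut(\gfr)^\circ$. Take the model of Lemma~\ref{l:nocancel}, and let $D_\infty$ be the sum of the $D_i$ with $\gamma_i\ne1$. The representation extends to $\ol X\setminus D_\infty$, where it is still big. By Theorem~\ref{t:CDY} the divisor $K_{\ol X}+D_\infty$ is big. So for some $k$ there are sections $\omega_0,\dots,\omega_n$ of $k(K_{\ol X}+D_\infty)-D_\infty$ with algebraically independent ratios.

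If the center of $v$ is not contained in $D_\infty$, then $a_v(\omega_j)\ge1$. Otherwise $a_v(\omega_j)>0$ by (V3), applied to the pair $(\ol X,D_\infty)$. In this case the monodromy around $v$ is conjugate to $\prod\gamma_i^{v(D_i)}$. It is non-trivial by Lemma~\ref{l:nocancel}, so $m(v)=\infty$. This proves \eqref{e:good}.

In general, Selberg's lemma gives a torsion-free normal subgroup $\Gamma'\subseteq\Gamma\cap\Aut(\gfr)^\circ$ of finite index in $\Gamma$. Put $X'=X_{\Gamma'}$. For $k\ge1$ let $R_k$ consist of $0$ and the rational $k$-canonical forms on $X'$ which satisfy \eqref{e:good} for all valuations of $\bbc(X')$. Then $R=\bbc\oplus\bigoplus_kR_k$ is a graded domain on which $\Gamma/\Gamma'$ acts. By the first case it has transcendence degree $n+1$. It is integral over its ring of invariants. So there are $n+1$ algebraically independent invariant forms, and after raising them to powers we may assume that they have the same degree. They descend to forms $\omega_j$ on $X$ with algebraically independent ratios.

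Let $w$ be a valuation of $\bbc(X')$ over $v$, with ramification index $e$. Then $e$ is the order of the local monodromy in $\Gamma/\Gamma'$, and so $m(v)=e\,m(w)$. By (V2), condition \eqref{e:good} for $w$ implies it for $v$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:criterion}.}
We may assume that $\rho$ is big. Take the forms of Proposition~\ref{p:forms}. Choose a log model on which the linear system that they span is the sum of a base point free system and a fixed part supported on $D$. Put $b_i=\min_ja_{D_i}(\omega_j)$. Then $b_i>0$, and the $\omega_j$ are sections without common zeros of the big divisor
\[
P:=k(K_{\ol X}+D)-k\sum_ib_iD_i.
\]
This description is preserved by the blow-ups of Lemma~\ref{l:blowup}. So we may assume that $b_i+b_j\ge1$ whenever $D_i$ and $D_j$ are distinct and meet. Put
\[
F:=\{\gamma_i^e\mid 1\le e<1/b_i,\ \text{$i$ arbitrary}\}.
\]
By \eqref{e:good} the order of $\gamma_i$ is at least $1/b_i$. Hence $1\notin F$.

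Let $H$ have index $N$, with $\fix(\gamma,H)\le\alpha$ for all $\gamma\in F$. Let $Z_i$ be the part of $\pi^*D_i$ with ramification index less than $1/b_i$. By (C3) its degree over $D_i$ is at most $|F|\alpha N$. If $\alpha$ is small enough, Proposition~\ref{p:vanishing} shows that
\[
P':=\pi^*P-k\sum_iZ_i
\]
is big. A non-zero section $s$ of $tP'$, with $t\ge1$, is a rational $tk$-canonical form on $X_H$. It remains to show that it is regular on a smooth projective model.

Let $w$ be a divisorial valuation of $\bbc(X_H)$, and let $\eta$ be a local generator of $K_{\ol X}+D$. By (V2) and (V3),
\[
a_w(s)\ge a_w(\eta)+\sum_ib_i\,w(\pi^*D_i)+\sum_iw(Z_i),
\]
and every term is non-negative. Consider the center of $w$ on $\ol X$.
\begin{enumerate}
\item If it is not contained in $D$, then $a_w(\eta)\ge1$.
\item If it is contained in two components $D_i$ and $D_j$, then the first sum is at least $b_i+b_j\ge1$.
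\item Suppose that it is contained in exactly one component $D_i$. If the center of $w$ on $\ol Y$ lies in $Z_i$, then $w(Z_i)\ge1$. Otherwise it lies in a component of ramification index $e\ge1/b_i$. Then $b_i\,w(\pi^*D_i)\ge b_ie\ge1$ by (C2).
\end{enumerate}
In all cases $a_w(s)\ge1$, so $s$ is regular by (V1). Since $P'$ is big, $X_H$ is of general type.\qed

\section{General type: the case of arbitrary level.}
Let $\Gamma\subseteq\GL_m(\bbz[1/q_0])$ be finitely generated, with Zariski-closure $\bbg$. Suppose that $\gfr=\Lie\bbg$ is simple over $\bbq$. The centralizer $Z$ of $\bbg^\circ$ in $\Gamma$ is a finite normal subgroup, and $\Gamma/Z$ embeds in $\Aut(\gfr)$.

\begin{prop}\label{p:fixadelic}
Let $\gamma\in\Gamma\setminus Z$ and $\alpha>0$. Only finitely many congruence subgroups $H$ of $\Gamma$ satisfy $\fix(\gamma,H)\ge\alpha$.
\end{prop}
\begin{proof}
Let $\wh\Gamma$ and $\wh H$ be the closures of $\Gamma$ and $H$ in $\prod_{p\nmid q_0}\GL_m(\bbz_p)$. Let $\iota:\wt\bbg\to\bbg^\circ$ be the simply-connected cover. Fix a matrix embedding of $\wt\bbg$ and put $G_p=\wt\bbg(\bbz_p)$. By strong approximation (\cite[Theorem 5.4]{Nor}; see also~\cite[\S2.3]{SG}) there are open subgroups $K_p\subseteq G_p$, equal to $G_p$ for almost all $p$, such that $K=\prod_{p\nmid q_0}K_p$ is mapped by $\iota$ onto an open subgroup of $\wh\Gamma$. Fix representatives $t\in\Gamma$ for the cosets $t\,\iota(K)$.

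The number $\fix(\gamma,H)$ is the Haar measure of $\{g\in\wh\Gamma\mid g^{-1}\gamma g\in\wh H\}$. If it is at least $\alpha$, then for one of the finitely many elements $\gamma'=t^{-1}\gamma t$ the set
\[
A=\{g\in K\mid \iota(g)^{-1}\gamma'\iota(g)\in\wh H\}
\]
has measure at least $\alpha$ in $K$. Let $\theta$ be the lift to $\wt\bbg$ of the automorphism $g\mapsto\gamma'^{-1}g\gamma'$, and put $c(g)=\theta(g)^{-1}g$. Then $\theta$ is non-trivial, and for $g,g'\in A$ we have
\begin{equation}\label{e:conj}
\iota\bigl(c(g)^{-1}c(g')\bigr)=\bigl(\iota(g)^{-1}\gamma'\iota(g)\bigr)^{-1}\bigl(\iota(g')^{-1}\gamma'\iota(g')\bigr)\in\wh H.
\end{equation}

Fix a prime $p\nmid q_0$, and let $H_p$ be the group of all $h\in\wt\bbg(\bbq_p)$ such that $\iota(h)$, placed in the $p$-th coordinate, lies in $\wh H$. By Fubini's theorem we can fix the coordinates away from $p$ so that the resulting slice $A_p\subseteq K_p$ of $A$ has measure at least $\alpha$. By \eqref{e:conj}, the group $H_p$ contains $c(g)^{-1}c(g')$ for all $g,g'\in A_p$. We apply Proposition~\ref{p:open} of the appendix. Its group $\bbn$ is all of $\wt\bbg$, since $\gfr$ is simple. We get $[G_p:H_p\cap G_p]\le B$, with $B$ independent of $p$ and $H$.

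For large $p$ the group $G_p$ is generated by pro-$p$ subgroups, because $\wt\bbg(\mathbb F_p)$ is generated by unipotent elements. So $G_p$ has no proper open subgroup of index less than $p$. Hence $G_p\subseteq H_p$ for all $p$ beyond a bound independent of $H$. It follows that $\prod_p(H_p\cap K_p)$ has bounded index in $K$. Therefore $[\Gamma:H]=[\wh\Gamma:\wh H]$ is bounded. A finitely generated group has finitely many subgroups of bounded index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:adelic}]
Apply Theorem~\ref{t:criterion} to $\pi_1(X)\to\Gamma/Z$. If $H$ is a congruence subgroup, then so is $HZ$, and the map $H\mapsto HZ$ is finite-to-one. By Proposition~\ref{p:fixadelic}, the criterion applies to $HZ/Z$ for all but finitely many $H$. Finally, $X_H$ is a finite cover of $X_{HZ/Z}$.
\end{proof}

\section{General type: the $\ell$-adic case.}\label{s:ladic}
Let $\rho$ and $\Pi$ be as in Theorem~\ref{t:ladic}, and put $\gfr=\Lie\Pi$. Let $H\subseteq\Pi$ be a closed subgroup which is not open. An element of a normal subgroup contained in $H$ fixes every coset, so we first remove such subgroups.

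Let $\nfr\ne\gfr$ be the largest ideal of $\gfr$ contained in $\Lie H$. Let $\Pi^+$ be the stabilizer of $\nfr$ in $\Pi$. It contains $H$, and it is open because $\gfr$ has finitely many ideals. Put $X^+=X_{\Pi^+}$, and let
\[
\sigma:\Pi^+\to\Aut(\gfr/\nfr)
\]
be the adjoint action. Its kernel has Lie algebra $\nfr$, and its image $\Pi'$ is open. Let $\Gamma'$ be the image of $\pi_1(X^+)$ under $\sigma\circ\rho$. It is dense in $\Pi'$, so Theorem~\ref{t:criterion} applies to it. For $j$ so large that $\Pi_j\subseteq\Pi^+$, put $U_j'=\sigma(H\Pi_j)$.

\begin{lem}\label{l:fixladic}
For every $\gamma\in\Gamma'\setminus\{1\}$ we have $\fix(\gamma,\Gamma'\cap U_j')\to0$ as $j\to\infty$.
\end{lem}
\begin{proof}
The groups $U_j'$ decrease to $H'=\sigma(H)$. So the limit is the Haar measure of $\{g\in\Pi'\mid g^{-1}\gamma g\in H'\}$. Suppose that this is positive. Let $\bbg=\Aut(\gfr/\nfr)^\circ$. After replacing $\gamma$ by a conjugate in $\Pi'$, we find a closed set $A\subseteq\bbg(\bbz_\ell)$ of positive measure with $g^{-1}\gamma g\in H'$ for all $g\in A$. The automorphism $\theta(g)=\gamma^{-1}g\gamma$ of $\bbg$ is non-trivial. As in \eqref{e:conj}, the group $H'$ contains $c(g)^{-1}c(g')$ for all $g,g'\in A$. By Proposition~\ref{p:open}, the algebra $\Lie H'=(\Lie H)/\nfr$ contains a non-zero ideal of $\gfr/\nfr$. This contradicts the choice of $\nfr$.
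\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ladic}]
Suppose that the conclusion fails for open subgroups $U_i$ whose indices tend to infinity. By Lemma~\ref{l:limit} we may assume that they converge to a closed subgroup $H$ which is not open. By Lemma~\ref{l:fixladic} and Theorem~\ref{t:criterion}, for some $j$ the level variety $X^+_{U_j'}$ dominates a positive-dimensional variety of general type. For large $i$ we have $U_i\subseteq H\Pi_j\subseteq\sigma^{-1}(U_j')$. So $X_{U_i}$ covers $X^+_{U_j'}$, a contradiction.
\end{proof}

\section{Curves of bounded gonality.}
Here we prove Theorem~\ref{t:gonality}. The argument runs parallel to the previous ones, with an Arakelov inequality in place of Theorem~\ref{t:CDY}.

\subsection{Facts from Hodge theory.}
Let $\bbw$ be a polarizable variation of $\bbz$-Hodge structure on a smooth quasi-projective variety $S$. Let $\omega\ge0$ be the Chern form of the Hodge metric on the Griffiths bundle $\bigotimes_p\det F^p$. We use the following results.
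\begin{enumerate}
\item[(H1)] The Lie algebra of the Zariski-closure of the monodromy group is semisimple, and it is normalized by the generic Mumford--Tate group. If the monodromy is trivial, then the variation is constant~\cite{Del,Sch,And}.
\item[(H2)] The fibers of the period map are algebraic~\cite{CDK}. Their monodromy preserves a lattice and a positive definite form, so it is finite. Thus the period map is generically finite if the monodromy representation is big.
\item[(H3)] If $S$ is a curve, then $\bbw$ extends across the punctures with trivial monodromy. If $S$ is $\bbp^1$ minus $s$ points, then $\int_S\omega\le c_0s$, where $c_0$ depends only on the Hodge numbers. This is the Schwarz lemma for period maps~\cite{GS,Gri}.
\item[(H4)] The local monodromies become unipotent on a finite \'etale cover. When they are unipotent, the Griffiths bundle extends to a line bundle $\lambda$ on any normal crossing compactification, and $\deg f^*\lambda=\int f^*\omega$ for every complete curve $f$ not contained in the boundary. If the period map is generically finite, then $\lambda$ is big~\cite{Gri,Sch,CKS}.
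\end{enumerate}

\subsection{Rational curves on level varieties.}
\begin{prop}\label{p:rational}
Suppose that the monodromy representation $\pi_1(S)\to\Gamma$ of $\bbw$ is big. Then there are a finite set $F\subseteq\Gamma\setminus\{1\}$ and $\alpha>0$ with the following property. If $H$ has finite index in $\Gamma$ and $\fix(\gamma,H)\le\alpha$ for all $\gamma\in F$, then there is a proper closed subset of $S_H$ which contains the image of every non-constant morphism from an open subset of $\bbp^1$.
\end{prop}
\begin{proof}
Fix a log model $(\ol S,D)$, and an ample divisor $A$ such that $A-D$ is ample. For a map $f:\bbp^1\to\ol S$ with image not contained in $D$, let $s(f)$ be the number of points of $f^{-1}(D)$ around which $f^*\bbw$ has non-trivial monodromy.

{\bf Claim.} There is a positive integer $c$ such that $\deg f^*A\le c\,s(f)$ for all $f$ whose image is not contained in a fixed proper closed subset.

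To see this, take a finite \'etale cover as in (H4), with a normal crossing compactification mapping to $\ol S$. By (H2) and (H4), for some $k$ the difference of $k\lambda$ and the pull-back of $A$ is effective. Suppose that $f$ does not map into $D$ or into the image of this effective divisor. Lift $f$ to a complete curve $C'$ of degree $\delta$ over $\bbp^1$. By (H4) and (H3),
\[
\delta\deg f^*A\le k\deg_{C'}\lambda=k\delta\int f^*\omega\le k\delta c_0\,s(f).
\]
This proves the claim.

Put $M=4c$ and apply Lemma~\ref{l:blowup} to $D/M$. Denote the new boundary components by $D_i$, and keep the letters $A$ and $D$ for the pull-backs. Then $A$ is big, $A-D$ is nef, and the multiplicities in $D$ of two components which meet add up to at least $M$. Put
\[
F:=\{\gamma_i^e\mid1\le e<M,\ \text{$i$ arbitrary}\}\setminus\{1\}.
\]
Let $\pi:\ol Y\to\ol S$ be the normalization of the new model in $S_H$. Let $Z_i$ be the part of $\pi^*D_i$ whose ramification index $e$ satisfies $e<M$ and $\gamma_i^e\ne1$, and put $Z=\sum Z_i$. By (C3) and Proposition~\ref{p:vanishing}, the divisor $\pi^*A-MZ$ is big if $\alpha$ is small enough. So every $\wt f:\bbp^1\to\ol Y$ whose image is not contained in a certain proper closed subset satisfies
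\[
M\deg\wt f^*Z\le\deg f^*A,\qquad\text{where }f=\pi\circ\wt f.
\]
We enlarge this subset so that it contains the boundary and so that the claim applies to $f$.

Consider a point counted by $s(f)$. If its image lies on two boundary components, or on one with contact order at least $M$, then it contributes at least $M$ to $\deg f^*D$. Otherwise its image lies on a single $D_i$, with contact order $t<M$, and the local monodromy is $\gamma_i^t\ne1$. By (C2), the component of $\pi^{-1}(D_i)$ through which $\wt f$ passes has a ramification index $e$ dividing $t$. Then $e<M$ and $\gamma_i^e\ne1$, so the point maps into $Z$. Therefore
\[
s(f)\le\frac{\deg f^*D}{M}+\deg\wt f^*Z\le\frac{2\deg f^*A}{M}=\frac{\deg f^*A}{2c}.
\]
Together with the claim this gives $\deg f^*A=0$. Hence $f$ is constant, and so is $\wt f$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:gonality}.}
Removing points from $C$ does not change its monodromy group, and we do so freely.

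{\bf Step 1. Reduction to rational curves.} Let $C\to C_0\subseteq\bbp^1$ be finite \'etale of degree $d'\le d$. Choose a function on $C$ which is injective on the fibers. Together with $C\to X$ it gives a map from $C_0$ to the smooth variety $W$ of unordered $d'$-tuples of distinct points of $X\times\bba^1$. The tautological cover of $W$ maps to $X$. Pulling back $\bbv$ and pushing it down, we get a polarizable variation on $W$, whose $\ell$-adic monodromy group lies in the wreath product $\Pi\wr S_{d'}$. The monodromy group of $C$ is obtained from that of $C_0$ by taking the stabilizer of a summand and restricting to that summand. So the theorem for rational curves in $W$, for each $d'\le d$, implies the theorem for $X$.

{\bf Step 2. Passing to a limit.} Suppose that there are rational curves $C_i\to X$ whose groups $H_i\subseteq\Pi$ are pairwise non-conjugate. Choose a minimal closed subset of $X$ containing infinitely many of their images. It is irreducible. Replace $X$ by its smooth locus and pass to a subsequence. Then every proper closed subset of $X$ contains only finitely many of the images, and the $H_i$ are still pairwise non-conjugate. By Lemma~\ref{l:limit} we may assume that the $H_i$ converge to a subgroup $H$, which is not open.

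Let $\gfr_\bbq$ be the Lie algebra of the Zariski-closure of the monodromy group. It is semisimple by (H1). The Lie algebra of $\Pi$ has the same derived algebra as its algebraic hull~\cite[Corollary 7.9]{Borel}, so it equals $\gfr=\gfr_\bbq\otimes\bbq_\ell$. We can therefore use the objects $\nfr$, $\Pi^+$, $X^+$, $\sigma$, $\Gamma'$ and $U_j'$ of Section~\ref{s:ladic}.

{\bf Step 3. The group $\Gamma'$ is the monodromy group of a variation.} Let $\gfr'\subseteq\gfr_\bbq$ be the sum of the $\bbq$-simple ideals $\sfr$ such that $\sfr\otimes\bbq_\ell\not\subseteq\nfr$. It is stable under $\pi_1(X^+)$. By (H1) it is stable under the generic Mumford--Tate group, which is connected. So it defines a polarizable subvariation $\bbw$ of $\End\bbv$ on $X^+$.

An element of $\pi_1(X^+)$ which acts trivially on $\gfr'$ acts trivially on $\gfr/\nfr$. Conversely, suppose that it acts trivially on $\gfr/\nfr$, and let $\sfr$ be a simple ideal of $\gfr'$. The largest ideal of $\gfr$ which it fixes pointwise is defined over $\bbq$. This ideal meets $\sfr\otimes\bbq_\ell$ non-trivially, so it contains $\sfr$. Hence the monodromy group of $\bbw$ is identified with $\Gamma'$.

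Apply Lemma~\ref{l:descent} to $\pi_1(X^+)\to\Gamma'$. The variation $\bbw$ is constant on the fibers of the resulting map, by (H1). So it descends to a variation on $S$ with big monodromy.

{\bf Step 4. Conclusion.} By Lemma~\ref{l:fixladic}, Proposition~\ref{p:rational} applies to $S_{U_j'}$ for some $j$. For large $i$ we have $H_i\subseteq H\Pi_j$. So $C_i$ lifts to $X_{H\Pi_j}$, which dominates $S_{U_j'}$. By Step 2, for large $i$ an open subset of $C_i$ maps to $S_{U_j'}$, and its image is not contained in the exceptional subset of Proposition~\ref{p:rational}. This map is therefore constant. It follows that $H_i\subseteq\ker\sigma$ for all large $i$, and hence that $H\subseteq\ker\sigma$.

But $\Lie H\supseteq\nfr=\Lie(\ker\sigma)$, so $H$ is open in $\ker\sigma$. Lemma~\ref{l:limit}, applied to the group $\ker\sigma$, gives $H_i=H$ for all large $i$. This is a contradiction.\qed

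\section{Appendix A: open images of products of conjugates.}
We prove the multiplicative counterpart of the open image results of~\cite[Appendix A]{SG} that was used above. Those results concern the image of a ball. We need to allow an arbitrary set of positive measure, and so we replace Hensel's lemma by the change of variables formula.

Either let $k=\bbq$ and let $p$ run through all primes, or let $k=\bbq_\ell$ and $p=\ell$. Let $\bbg\subseteq\GL_m$ be a connected semisimple $k$-group, and let $\theta$ be a non-trivial $k$-automorphism of $\bbg$. Put $c(g)=\theta(g)^{-1}g$, and let $\bbn$ be the algebraic subgroup generated by $c(\bbg)$. Put $G_p=\bbg(\bbq_p)\cap\GL_m(\bbz_p)$ and $N_p=\bbn(\bbq_p)\cap G_p$.

\begin{prop}\label{p:open}
The group $\bbn$ is a non-trivial connected normal $k$-subgroup of $\bbg$. For every $\alpha>0$ there is a number $B$, independent of $p$, with the following property. Let $A\subseteq G_p$ be a closed set of normalized Haar measure at least $\alpha$. Let $H$ be a closed subgroup of $\bbg(\bbq_p)$ which contains $c(g)^{-1}c(g')$ for all $g,g'\in A$. Then $[N_p:H\cap N_p]\le B$.
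\end{prop}
\begin{proof}
The set $c(\bbg)$ is irreducible, contains $1$, and is not $\{1\}$. So $\bbn$ is connected and non-trivial. It is normal because $h^{-1}c(g)h=c(h)^{-1}c(gh)$. Put $r=\dim\bbg$ and define
\[
\Psi:\bbg^{2r}\to\bbn,\qquad\Psi(g_1,g_1',\dots,g_r,g_r')=\prod_{i=1}^rc(g_i)^{-1}c(g_i').
\]
The closures of the successive powers of $c(\bbg)^{-1}c(\bbg)$ are irreducible, and their dimensions increase until they reach $\bbn$. Hence $\Psi$ is dominant.

Choose matrix entries $f_1,\dots,f_s$ on $\bbg^{2r}$ such that
\[
\Phi=(\Psi,f_1,\dots,f_s):\bbg^{2r}\to\bbn\times\bba^s
\]
is dominant and generically finite. Fix invariant volume forms over $k$ on all these groups, and write $\vol$ for the associated $p$-adic measures. The Jacobian $J$ of $\Phi$ is a non-zero regular function. On the open set $\{J\ne0\}$ the map $\Phi$ is \'etale, and its fibers have at most $e$ points for some $e$. Since $\Psi(A^{2r})\subseteq H$ and $f_i(A^{2r})\subseteq\bbz_p$, the change of variables formula gives
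\begin{equation}\label{e:change}
\int_{A^{2r}}|J|_p\;d\!\vol\le e\,\vol\bigl(H\cap\Psi(G_p^{2r})\bigr).
\end{equation}

We now check that the remaining quantities are uniform in $p$.
\begin{enumerate}
\item The numbers $\vol(G_p)$ and $\vol(N_p)$ are bounded above and below. Indeed, for almost all $p$ the first one is $p^{-\dim\bbg}|\bbg(\mathbb F_p)|$, which tends to $1$, and the same holds for $\bbn$.
\item For almost all $p$ we have $\Psi(G_p^{2r})\subseteq N_p$. For each other $p$, this compact set meets finitely many cosets of $N_p$. So the right side of \eqref{e:change} is at most a constant times $\vol(H\cap N_p)$.
\item There is $t\in(0,1]$ such that, for every $p$, the set $\{|J|_p<t\}$ has normalized measure at most $\alpha^{2r}/2$ in $G_p^{2r}$. Indeed, for large $p$ the reduction of $J$ is a non-zero function, so $\{|J|_p<1\}$ has measure $O(1/p)$. For each of the finitely many remaining primes, the zero set of $J$ has measure zero.
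\end{enumerate}
By (3), the left side of \eqref{e:change} is at least $\frac12t\alpha^{2r}\vol(G_p)^{2r}$. By (1) and (2), the ratio $\vol(H\cap N_p)/\vol(N_p)$ is bounded below independently of $p$, $A$ and $H$. This ratio is the inverse of $[N_p:H\cap N_p]$.
\end{proof}

\end{document}
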